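\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\P{\mathbb{P}}
\def\J{\mathcal{J}}
\def\cB{\mathcal{B}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cT{\mathcal{T}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\one{\mathbf{1}}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\rat{\mathrm{Rat}}
\def\bif{\mathrm{bif}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Stochastic rational maps and the bifurcation measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

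\begin{document}

\begin{abstract}
A rational map is called stochastic if it preserves a probability measure equivalent to Lebesgue measure. We prove that the support of the bifurcation measure of the moduli space $\mathcal{M}_d$ is exactly the closure of the set of stochastic maps. We also prove that a rational map with $k$ critical points in its Julia set lies in the support of the $k$-th bifurcation current as soon as almost every orbit converges to an attracting cycle. No assumption is made on the critical orbits. It follows that all these maps are limits of hyperbolic maps, and that every stochastic map is a limit of strictly postcritically finite maps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\geq2$, let $\rat_d$ be the space of rational maps of degree $d$ of $\P^1$, and let $\mathcal{M}_d$ be its quotient by M\"obius conjugacy. The \emph{bifurcation locus} is the set of maps $f$ near which the Julia set $\J_f$ does not move holomorphically \cite{MSS}. Let $L(f)$ be the Lyapunov exponent of the measure of maximal entropy of $f$. By DeMarco \cite{DeM}, the function $L$ is continuous and plurisubharmonic (psh), and the bifurcation locus is the support of $T_\bif:=dd^cL$. The powers $T_\bif^k$ were introduced by Bassanelli and Berteloot \cite{BB}. They single out the maps at which $k$ critical points bifurcate independently.

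\begin{definition}
The \emph{bifurcation measure} $\mu_\bif$ is the measure induced on $\mathcal{M}_d$ by $T_\bif^{2d-2}$.
\end{definition}

Membership of $\supp(\mu_\bif)$ is a closing lemma for all the critical orbits at once. Indeed, by Buff and Epstein \cite{BE} and Buff and Gauthier \cite{BG}, this support is the closure of the set of \emph{strictly postcritically finite} maps, those whose critical points are all preperiodic to repelling cycles. It is also contained in the closure of the set of hyperbolic maps.

Rees \cite{Rees} proved that the bifurcation locus has positive volume, by finding a set of positive volume of maps of the first of the following two kinds.

\begin{definition}
A rational map is \emph{stochastic} if it preserves a probability measure equivalent to the Lebesgue measure of $\P^1$. It is \emph{regular} if Lebesgue almost every orbit converges to an attracting cycle.
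\end{definition}

Any map with an absolutely continuous ergodic invariant probability measure of positive exponent is stochastic \cite{Led,Dob}. A regular map need not be hyperbolic: the condition means that $\J_f$ has zero area and that there is no parabolic basin or rotation domain.

Astorg, Gauthier, Mihalache and Vigny \cite{AGMV} proved that $\supp(\mu_\bif)$ itself has positive volume. They showed that it contains the Collet--Eckmann maps which satisfy several further quantitative conditions on the recurrence of the critical orbits, and such maps are abundant by Aspenberg \cite{Asp}. They asked whether every Collet--Eckmann map is a limit of hyperbolic maps. Their work suggests a broader problem.

\begin{question}
Can one tell that $[f]\in\supp(\mu_\bif)$ from the behavior of Lebesgue typical orbits alone?
\end{question}

Our main result gives a positive answer, and describes the support.

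\begin{Theorem}\label{tm:main}
The class of every stochastic rational map of degree $d\geq2$ belongs to $\supp(\mu_\bif)$. Moreover,
\[\supp(\mu_\bif)=\overline{\{[f]\in\mathcal{M}_d\, ;\ f\text{ is stochastic}\}}.\]
\end{Theorem}

In particular, the positivity of the volume of $\supp(\mu_\bif)$ follows from Rees' original theorem. There is a counterpart for maps with attracting cycles.

\begin{Theorem}\label{tm:regular}
Let $f\in\rat_d$ be regular, with $k\geq1$ critical points in $\J_f$ counted with multiplicity. Then $f\in\supp(T_\bif^k)$.
\end{Theorem}

\begin{Corollary}\label{cor:approx}
Every regular or stochastic rational map is a limit of hyperbolic maps. Every stochastic map is a limit of strictly postcritically finite maps.
\end{Corollary}

Every Collet--Eckmann map, and more generally every topological Collet--Eckmann map, is regular or stochastic \cite{PR,PRS,PRL}. So the question of \cite{AGMV} is a special case of the corollary.

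\medskip

Earlier results of this type start from a control of the critical orbits. Besides \cite{BE} and \cite{AGMV}, Gauthier \cite{Ga1} proved that Misiurewicz maps lie in the supports of the currents $T_\bif^k$. Rivera-Letelier \cite{RL} obtained a connecting lemma for backward contracting maps. Aspenberg, Bylund and Cui \cite{ABC} showed that slowly recurrent Collet--Eckmann maps with non-empty Fatou set are density points of hyperbolic maps. In one-dimensional families, Ji and Xie \cite{JX} obtained a phase-parameter similarity under the topological Collet--Eckmann condition and polynomial recurrence.

Our hypotheses say nothing directly about the critical orbits, which form a set of measure zero. What they give classically is the absence of invariant line fields, outside the flexible Latt\`es family, and hence the activity of \emph{one} critical point \cite{MSS}. This argument cannot be iterated, since a first perturbation destroys the hypothesis. Nor can it be applied directly to the higher currents, since the vanishing of a Monge--Amp\`ere measure need not produce a holomorphic disc along which the potential is harmonic (see \cite{Duj}).

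We use neither transversality nor expansion along the critical orbits. For this reason the proof of Theorem~\ref{tm:main} works in any family.

\begin{Theorem}\label{tm:family}
Let $(f_\la)_{\la\in\Lambda}$ be a holomorphic family of rational maps over a complex manifold of dimension $n\geq1$. Assume that $f_{\la_0}$ is stochastic and is not a flexible Latt\`es map, and that $\la_0$ is isolated among the parameters $\la$ for which $f_\la$ is conjugate to $f_{\la_0}$. Then $\la_0\in\supp\big((dd^cL)^n\big)$.
\end{Theorem}

The idea is that regular and stochastic maps are extremal, because their inverse branches already fill all the available area. It has two ancestors. Bassanelli and Berteloot \cite{BB} placed the rigid Latt\`es maps in $\supp(\mu_\bif)$ by observing that they are strict minima of $L$. Astala \cite{Ast} bounded the distortion of area in a holomorphic motion by playing the harmonicity of logarithmic derivatives against a bound on the total area. Here is an outline of the proof of Theorem~\ref{tm:family}.
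\begin{itemize}
\item If $(dd^cL)^n$ vanishes near $\la_0$, a theorem of Poletsky gives discs centered at $\la_0$ whose boundaries stay mostly away from $\la_0$, and on which $L$ is almost harmonic (Lemma~\ref{lm:discs}). We move the parameter by Brownian motion in such a disc.
\item We follow a random backward orbit of $f$ along this motion. At each depth the critical points cause a bounded amount of ramification, while each branch has exponentially small probability. Together with the conservation of area, this shows that the logarithm of the derivative along the orbit changes by an amount bounded in probability, \emph{uniformly in the length of the orbit} (Lemma~\ref{lm:tight}).
\item A random orbit makes long visits to any given repelling cycle. If the modulus of the multiplier had changed, one such visit would change the derivative by a large factor. Lemmas~\ref{lm:survive} and~\ref{lm:stay} ensure that the rest of the orbit cannot compensate for this.
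\item Hence the multipliers cannot move, which contradicts a theorem of McMullen.
\end{itemize}

We do not treat maps with $\J_f=\P^1$ which are not stochastic, nor Julia sets of positive area other than $\P^1$.

\subsection*{Structure of the paper}
Section~\ref{sec:currents} contains the pluripotential tools. In Section~\ref{sec:regular} we prove Theorem~\ref{tm:regular}, starting with the model case of polynomials. Section~\ref{sec:single} describes the backward orbits of a single stochastic map. In Section~\ref{sec:moving} we let the map vary and prove Theorem~\ref{tm:family}. Theorem~\ref{tm:main} and Corollary~\ref{cor:approx} are deduced in Section~\ref{sec:proofs}.

\section{Background on the bifurcation currents}\label{sec:currents}

We write $\omega$ for the spherical area form of mass $1$, and $|Dg|$ for the norm of the derivative of $g$ in the spherical metric. The letter $C$ denotes constants which may change from line to line, and $a\asymp b$ means $C^{-1}b\leq a\leq Cb$.

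\subsection{The Green function and the Lyapunov exponent}

Let $(f_\la)_{\la\in\Lambda}$ be a holomorphic family and let $\la_0\in\Lambda$. After shrinking $\Lambda$, we may lift the family to homogeneous polynomial maps $F_\la$ of $\C^2$. The Green function
\[G_\la(Y):=\lim_{k\to\infty}d^{-k}\log\|F_\la^k(Y)\|\]
is continuous and psh in $(\la,Y)\in\Lambda\times(\C^2\setminus\{0\})$, and $G_\la\circ F_\la=d\, G_\la$. The difference $\gamma_\la:=G_\la-\log\|\cdot\|$ is a function on $\P^1$, which we may assume bounded uniformly in $\la$. The measure of maximal entropy is $\mu_\la=\omega+dd^c\gamma_\la$.

Let $\sigma$ be a holomorphic section of $\C^2\setminus\{0\}\to\P^1$ near the critical set of $f_{\la_0}$. DeMarco's formula \cite{DeM} says that, near $\la_0$,
\begin{equation}\label{eq:demarco}
L(\la)-\sum_{c}G_\la(\sigma(c))\quad\text{is pluriharmonic,}
\end{equation}
where $c$ runs over the critical points of $f_\la$ with multiplicity.

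For $y\in\P^1$ with lift $Y$, we set
\begin{equation}\label{eq:a}
a_\la(y):=\log|\det DF_\la(Y)|-(2d-2)G_\la(Y)-\log d .
\end{equation}
Since $|Df_\la(y)|=d^{-1}|\det DF_\la(Y)|\,\|Y\|^2\|F_\la(Y)\|^{-2}$, we have
\begin{equation}\label{eq:cob}
a_\la=\log|Df_\la|+2\gamma_\la-2\gamma_\la\circ f_\la .
\end{equation}

\begin{lemma}\label{lm:average}
There is $C$ such that for all $\la$ and all $k\geq1$,
\[\Big|\int_{\P^1}\sum_{f_\la^k(y)=z}a_\la(y)\,d\omega(z)-d^kL(\la)\Big|\leq C.\]
\end{lemma}

\begin{proof}
The integral is $\int a_\la\,(f_\la^k)^*\omega$, and $(f_\la^k)^*\omega=d^k\mu_\la-dd^c(\gamma_\la\circ f_\la^k)$. By \eqref{eq:cob}, $\int a_\la\,\mu_\la=L(\la)$. The remaining term is $-\int\gamma_\la\circ f_\la^k\;dd^ca_\la$. It is bounded, because $dd^ca_\la$ is the difference of two positive measures of mass $2d-2$.
\end{proof}

\subsection{Maximality and almost stable discs}

We use the following restriction property \cite[Lemma 6.3]{Ga1}: if $T_\bif^k$ vanishes on an open set, then $(dd^cL|_V)^k=0$ for every $k$-dimensional submanifold $V$ of this open set. We also need the domination principle, in the following form.

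\begin{lemma}\label{lm:domination}
Let $X$ be a connected complex manifold of dimension $k$ with a bounded holomorphic map $\pi:X\to\C^l$ of generic rank $k$. Let $u$ be continuous and psh on $X$, with $(dd^cu)^k=0$. If $v\geq0$ is bounded with compact support and $u+v$ is psh, then $v=0$.
\end{lemma}

\begin{proof}
Otherwise choose $0<\delta<\sup v$ and $\delta'>0$ with $\delta'\|\pi\|^2<\delta$. Let $u':=u+v-\delta+\delta'\|\pi\|^2$. The set $\{u<u'\}$ is relatively compact and non-empty. It has positive volume, since both functions are psh. The comparison principle \cite{BT} gives the contradiction
\[0<\int_{\{u<u'\}}(\delta'dd^c\|\pi\|^2)^k\leq\int_{\{u<u'\}}(dd^cu')^k\leq\int_{\{u<u'\}}(dd^cu)^k=0.\qedhere\]
\end{proof}

By a \emph{disc} in a neighborhood $\Omega$ of $\la_0$ we mean a holomorphic map $\varphi$ from a neighborhood of $\overline\D$ to $\Omega$, with $\varphi(0)=\la_0$. Its \emph{defect} is
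\[\eps(\varphi):=\int_{\partial\D}L\circ\varphi-L(\la_0)\geq0,\]
where $\partial\D$ carries the normalized length.

\begin{lemma}\label{lm:discs}
Let $\Omega\ni\la_0$ be a bounded domain in a chart of $\Lambda$, on which $(dd^cL)^{\dim\Lambda}=0$. Let $Q\subset\Omega$ be compact and let $\delta>0$. Then there is a disc $\varphi$ in $\Omega$ with $\eps(\varphi)<\delta$, such that $\varphi^{-1}(Q)\cap\partial\D$ has measure less than $\delta$.
\end{lemma}

\begin{proof}
Let $\chi:\Omega\to[0,1]$ be continuous, with compact support, and equal to $1$ on $Q$. Let $\hat L(\la)$ be the infimum of $\int_{\partial\D}(L+\chi)\circ\varphi$ over all holomorphic maps $\varphi$ from a neighborhood of $\overline\D$ to $\Omega$ with $\varphi(0)=\la$. Poletsky's theorem \cite{Pol} states that such an envelope of an upper semicontinuous function is psh. Clearly $L\leq\hat L\leq L+\chi$, so $\hat L=L$ by Lemma~\ref{lm:domination}. At $\la_0$, this means that $\eps(\varphi)+\int_{\partial\D}\chi\circ\varphi$ can be made arbitrarily small.
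\end{proof}

\section{Regular maps and the area theorem}\label{sec:regular}

In this section, areas are Euclidean.

\subsection{Polynomials: a model case}

Let $\mathcal{C}_d$ be the connectedness locus in the space of monic centered polynomials $P_\la$ of degree $d$, and let $K_\la$ be the filled Julia set. Dujardin and Favre \cite{DF} proved that the support of the bifurcation measure of this family is the Shilov boundary of $\mathcal{C}_d$, and that Misiurewicz polynomials are dense in it.

\begin{proposition}\label{prop:poly}
This support is the closure of $\{\la\in\mathcal{C}_d\, ;\ \area(K_\la)=0\}$.
\end{proposition}

\begin{proof}
For $\la\in\mathcal{C}_d$, the inverse B\"ottcher map $z+\sum_{j\geq1}b_j(\la)z^{-j}$ is univalent on $\{|z|>1\}$. The $b_j$ are polynomials in $\la$, they determine $\la$, and
\[\area(K_\la)=\pi\Big(1-\sum j|b_j(\la)|^2\Big).\]
Suppose that $\area(K_{\la_0})=0$. Let $m$ be a probability measure on the Shilov boundary which represents $\la_0$. Then
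\[1=\sum j\Big|\int b_j\,dm\Big|^2\leq\int\sum j|b_j|^2\,dm\leq1 .\]
So each $b_j$ is constant $m$-almost everywhere, and $m=\delta_{\la_0}$. The other inclusion holds because Misiurewicz polynomials have $\area(K_\la)=0$.
\end{proof}

We now prove Theorem~\ref{tm:regular}. Let $f$ be regular, with $k\geq1$ critical points in $\J_f$. Let $A$ be the finite set of its attracting periodic points. We may assume that $\infty\in A$. For $g$ close to $f$, we call \emph{free} the $k$ critical points of $g$ which are close to the critical points of $f$ in $\J_f$.

\subsection{First step: freezing the dynamics near the attracting cycles}

\begin{lemma}\label{lm:freeze}
There exist an irreducible analytic germ $V\subset\rat_d$ at $f$ of dimension $k$, an integer $n_0$, and a union $U$ of Jordan domains around the points of $A$ with $f(\overline U)\subset U$ and $f^n\to A$ uniformly on $\overline U$, with the following property. There are univalent maps $\psi_g$ defined near $\overline U$, holomorphic in $g\in V$, with $\psi_f=\mathrm{id}$, such that:
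\begin{enumerate}
\item $\psi_g\circ f=g\circ\psi_g$ on $\overline U$;
\item if $c\notin\J_f$ is a critical point of $f$, then $f^{n_0}(c)\in U$, and every critical point $c'$ of $g$ close to $c$ satisfies $g^{n_0}(c')=\psi_g(f^{n_0}(c))$;
\item $\psi_g(z)=z+O(1/z)$ at $\infty$;
\item $\psi_g$ is the identity near $\infty$ only for $g=f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take for $U$ a union of small round discs in K\oe nigs or B\"ottcher coordinates, and take $n_0$ large. We claim that (1) and (2) can be obtained by imposing one holomorphic equation for each critical point outside $\J_f$, counted with multiplicity.

Consider first a superattracting cycle. We require that its continuation keep the same local degrees. This takes one equation for each critical point on the cycle. The B\"ottcher coordinates then depend holomorphically on $g$, and they define $\psi_g$. For any other critical point of multiplicity $l$ in the basin, (2) amounts to $l$ equations, on the power sums of the $l$ points $\psi_g^{-1}(g^{n_0}(c'))$.

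For a cycle with non-zero multiplier, we fix the multiplier, which takes one equation. The K\oe nigs coordinates then define $\psi_g$ up to a scaling factor. The basin contains a critical point which does not land on the cycle. We choose the factor so that the first power sum equation for this critical point, written in the K\oe nigs coordinate, holds identically. This saves one equation and proves the claim.

Condition (3) takes three more equations. The resulting germ has dimension at least $(2d+1)-(2d-2-k)-3=k$. We choose $V$ inside it.

Finally, let $p$ be the period of $\infty$. If $\psi_g=\mathrm{id}$ near $\infty$, then $g^p=f^p$. So $g$ permutes the fixed points of $f^{pj}$, where we fix $j$ such that there are more than $2d$ of them. If $g$ is close enough to $f$, it agrees with $f$ on this set, and $g=f$.
\end{proof}

We represent $V$ by its intersection with a small ball around $f$, so that Lemma~\ref{lm:freeze} holds on a slightly larger representative. Fix $R$ with $\{|z|\geq R\}\subset U$. Write $\psi_g(z)=z+\sum_{j\geq1}b_j(g)z^{-j}$ and
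\[\kappa(g):=\frac\pi2\sum_{j\geq1} j|b_j(g)|^2R^{-2j}.\]
The curve $\psi_g(\{|z|=R\})$ encloses the area $\pi R^2-2\kappa(g)$. The function $\kappa$ is continuous and vanishes only at $f$. So there is $\kappa_0>0$ such that $\{\kappa\leq\kappa_0\}$ is compact in $V$.

\subsection{Second step: construction of a barrier}

\begin{proof}[Proof of Theorem~\ref{tm:regular}]
Assume that $T_\bif^k=0$ on a neighborhood of $f$, which we may suppose to contain $V$. Let $X\to V$ be a desingularization, with $X$ connected. We identify functions on $V$ with their pull-backs, and we still write $f$ for a point of $X$ above $f$. The restriction property gives $(dd^cL)^k=0$ outside a proper analytic subset of $X$. Since $L$ is bounded, this holds on all of $X$.

\emph{Extending the conjugacy.} Let $S$ be the set of $x\in U$ such that $f^{n_0}(x)$ lies in the closure of the union of the critical orbits of $f$. It is countable and closed in $U$. The open sets $O_N:=f^{-N}(U\setminus S)$ exhaust $\P^1$ up to a null set, since $f$ is regular. Choose $N$ and a compact set $E\subset O_N\cap\{|z|<R\}$ with
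\[\area(E)\geq\pi R^2-\kappa_0/2 .\]
Let $X'$ be the component containing $f$ of the open set of $g\in X$ such that $g^N(c)\notin\psi_g(\overline U)$ for every free critical point $c$.

For $g\in X'$, the set $\psi_g(U\setminus S)$ contains no critical value of $g^N$. For the free critical points, this follows from the forward invariance of $\psi_g(U)$. For the others, if $g^j(c')=\psi_g(x)$, then applying $g^{n_0}$ gives $f^{j+n_0}(c)=f^{n_0}(x)$, so $x\in S$.

By path lifting, each path from $f$ to $g$ in $X'$ therefore continues the identity into an injective holomorphic map
\[H:O_N\longrightarrow\P^1,\qquad g^N\circ H=\psi_g\circ f^N .\]
There are finitely many determinations of $H$, they are locally holomorphic in $g$, and they all equal $\psi_g$ on $O_N\cap U$. As $U\setminus O_N$ is countable, injectivity forces $H(E)$ to lie inside the curve $\psi_g(\{|z|=R\})$. Hence
\[\re\int_EH'\leq\frac12\int_E\big(|H'|^2+1\big)\leq\pi R^2-\kappa(g).\]
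Let $\Phi(g)$ be the maximum of $\re\int_EH'-\pi R^2$ over all determinations. It is continuous and psh on $X'$, and
\begin{equation}\label{eq:Phi}
\Phi\leq-\kappa,\qquad\Phi(f)\geq-\kappa_0/2 .
\end{equation}

\emph{Cutting off at the boundary of $X'$.} Let $\sigma$ be a section defined near $A$ and near the critical points. For $n\geq1$ set
\[\Pi_n(g):=\frac1n\sum_{c\text{ free}}\ \sum_{p\in A}\Big(\log\big|F_g^n(\sigma(c))\wedge\sigma(\psi_g(p))\big|-d^nG_g(\sigma(c))\Big).\]
By \eqref{eq:demarco}, $\Pi_n+C_nL$ is psh for some $C_n>0$. Each term of the sum differs from the logarithm of the chordal distance between $g^n(c)$ and $\psi_g(p)$ by a uniformly bounded amount. In particular $\Pi_n(f)\geq-C/n$.

If $g\in\partial X'$, some free critical point satisfies $g^N(c)\in\psi_g(\overline U)$. Its orbit then converges to $\psi_g(A)$ at a uniform exponential rate. So there is $\alpha>0$ such that $\Pi_n\leq-\alpha$ on $\partial X'$ for all large $n$. Define
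\[v:=\max\Big(\Phi+\frac{\kappa_0}{\alpha}\Pi_n+\frac{3\kappa_0}4,\ 0\Big)\ \text{ on }X',\qquad v:=0\ \text{ on }X\setminus X'.\]
Fix $n$ large. Since $\Phi\leq0$ and $\Pi_n$ is upper semicontinuous, $v$ vanishes near $\partial X'$. So $v+CL$ is psh on $X$ for some $C>0$. Since $\Pi_n\leq C/n$ everywhere, \eqref{eq:Phi} shows that $v$ is bounded, that it vanishes where $\kappa>\kappa_0$, and that $v(f)>0$. This contradicts Lemma~\ref{lm:domination}.
\end{proof}

\section{Backward orbits of a stochastic map}\label{sec:single}

In this section and the next, we are in the setting of Theorem~\ref{tm:family}. We write $f:=f_{\la_0}$ and we let $\nu=u\,\omega$ be an invariant probability measure with $u>0$ almost everywhere. Almost every point is recurrent, so the classification of Fatou components gives $\J_f=\P^1$. We call \emph{postcritical} the points of the countable set formed by the forward critical orbits.

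\subsection{Test cycles}

\begin{lemma}\label{lm:cycles}
There are repelling periodic points $p_1,\ldots,p_q$ of $f$, of period at least $3$ and not postcritical, whose multipliers $\varrho_i(\la)$ have the following property. The parameter $\la_0$ is an isolated zero of
\[w=(w_1,\ldots,w_q),\qquad w_i(\la):=\log\frac{\varrho_i(\la)}{\varrho_i(\la_0)} .\]
\end{lemma}

\begin{proof}
Only finitely many cycles of $f$ are non-repelling or postcritical. Let $N_0\geq2$ bound their periods. By Noetherianity, finitely many cycles of period greater than $N_0$ define a germ $\{w=0\}$ on which the multiplier of every such cycle is constant.

Suppose that this germ contains a curve. The curve is then mapped into the algebraic set $Z\subset\rat_d$ of maps which have the same multipliers as $f$ in each period greater than $N_0$. The periods of the attracting cycles are bounded on $Z$. By McMullen \cite{McM}, an irreducible algebraic family with this property consists either of conjugate maps or of flexible Latt\`es maps. Both cases are excluded by our assumptions.
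\end{proof}

\subsection{Univalent branches}

We discard a completely invariant null set containing the critical points, so that $0<u<\infty$ and $u(z)=\sum_{f(y)=z}u(y)|Df(y)|^{-2}$ on its complement. Let $(y_k)_{k\geq0}$, with $f(y_{k+1})=y_k$, be the stationary random backward orbit in which $y_0$ has law $\nu$. Given $y_0$, the probability that $y_k$ equals a point $y\in f^{-k}(y_0)$ is
\[\pi_k(y):=\frac{u(y)}{u(f^k(y))\,|Df^k(y)|^2}.\]
We have $\pi_k(y_k)=\prod_{j=1}^k\pi_1(y_j)$ and $0<\pi_1<1$. By Birkhoff's theorem, $\pi_k(y_k)$ almost surely decays exponentially. So the events
\[\cG_K:=\big\{u(y_0)\leq K\ \text{ and }\ \pi_k(y_k)\leq Ke^{-k/K}\text{ for all }k\geq0\big\}\]
satisfy $\bP(\cG_K)\to1$ as $K\to\infty$.

A \emph{branch} on a disc $W$ is a sequence $h=(h_k)_{k\geq0}$ of holomorphic maps on $W$ with $h_0=\mathrm{id}$ and $f\circ h_{k+1}=h_k$. The orbit \emph{follows} $h$ if $y_0\in W$ and $y_k=h_k(y_0)$ for all $k$.

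Almost surely, the orbit follows a branch on some disc around $y_0$. This is the counting argument of \cite{FLM,Lyu}, which we recall. Fix $y_0$, and a disc $W\ni y_0$ containing no critical value of $f^{k_0}$. If the inverse branch $h_{k-1}$ along the orbit exists on $W$ but $h_k$ does not, then $k>k_0$ and $h_{k-1}(W)$ contains a critical value of $f$. Distinct inverse branches of $f^{k-1}$ have disjoint images, so this leaves at most $2d-2$ possibilities for $y_{k-1}$. The conditional probability of a failure within $\cG_K$ is thus at most $(2d-2)\sum_{k\geq k_0}Ke^{-k/K}$, which tends to $0$ as $k_0\to\infty$.

Choose a small linearizing neighborhood $V_i$ of each $p_i$. Every point which is not postcritical has a neighborhood on which, for each $i$, some inverse branch of an iterate of $f$ has image relatively compact in $V_i$. Using a countable family of discs, we can therefore fix
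\[D=\D(z_0,s),\qquad D'=\D(z_0,2s),\qquad D''=\D(z_0,4s)\]
in $\C$, with the following properties:
\begin{itemize}
\item $\overline{D''}$ does not meet the cycle of $p_1$;
\item for each $i$, some inverse branch on $D''$ has image relatively compact in $V_i$;
\item with positive probability, $y_0\in D$ and the orbit follows a branch on $D''$.
\end{itemize}
Let $\cH$ be the set of branches on $D''$. It is compact, as a projective limit of finite sets. For $H\subset\cH$ we write ``$h\in H$'' for the event that the orbit follows an element of $H$. We set
\[m(H):=\bP(y_0\in D,\ h\in H),\]
so that $m(\cH)>0$.

For $\la$ near $\la_0$, the inverse branches on $D'$ of the iterates of $f_\la$ omit the continuation of the cycle of $p_1$. By the theorems of Montel and Koebe, they have \emph{bounded distortion} on $D$: their spherical derivatives vary on $D$ by a uniformly bounded factor. Also, since $\J_f=\P^1$, the diameter of $h_k(D)$ tends to $0$ uniformly in $h\in\cH$.

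The next lemma is a form of the local product structure of Ledrappier \cite{Led}.

\begin{lemma}\label{lm:product}
For all Borel sets $A\subset D$ and $H\subset\cH$,
\[\bP(y_0\in A,\ h\in H)\asymp\omega(A)\,m(H).\]
Moreover, $\nu$ is ergodic.
\end{lemma}

\begin{proof}
Let $I$ be a Borel set with $f^{-1}(I)=I$. We prove that
\begin{equation}\label{eq:product}
\bP(y_0\in A\cap I,\ h\in H)\asymp\omega(A)\,\bP(y_0\in D\cap I,\ h\in H).
\end{equation}
By regularity, we may assume that $H$ is closed. The left-hand side is then the limit, as $k\to\infty$, of
\[\sum_{h_k}\int_{h_k(A)}u\one_I\,d\omega,\]
where $h_k$ runs over the distinct $k$-th terms of the elements of $H$. The sets $h_k(A)$ are disjoint. So replacing $u\one_I$ by a continuous function $\tilde u\geq0$ changes the sum by at most $\|u\one_I-\tilde u\|_{L^1}$. Since the diameters shrink, the new sum is $\sum\tilde u(h_k(z_0))\,\omega(h_k(A))+o(1)$. Bounded distortion gives $\omega(h_k(A))\asymp\omega(A)\,\omega(h_k(D))$. Comparing with the case $A=D$ and letting $\tilde u\to u\one_I$ in $L^1$, we get \eqref{eq:product}.

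The case $I=\P^1$ is the first assertion. For the second, replace $I$ by its complement if necessary, so that $\bP(y_0\in D\cap I,\ h\in\cH)>0$. Taking $A=D\setminus I$ in \eqref{eq:product} gives $\omega(D\setminus I)=0$. Some iterate maps $D$ onto $\P^1$, so $I$ has full measure.
\end{proof}

\subsection{Long visits to a test cycle}

Fix $i\leq q$. We compose the following three inverse branches: one from $D''$ into $V_i$; then $M$ times the local inverse at $p_i$ of the first return map; then one from a neighborhood of $p_i$ into a compact subset of $D$. The last one exists because $p_i$ is not postcritical.

All three persist under perturbation. So, for all large $M$ and all $\la$ in a neighborhood of $\la_0$ independent of $M$, we get an inverse branch
\[b^i_\la:D'\longrightarrow D\]
of an iterate $f_\la^{\ell_i}$, with $\ell_i=\ell_i(M)$, which is holomorphic in $\la$. It satisfies
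\begin{equation}\label{eq:block}
\Big|\log|Db^i_\la(z)|+M\log|\varrho_i(\la)|\Big|\leq C\qquad(z\in D'),
\end{equation}
where $C$ is independent of $M$ and $\la$.

Let $\cB^i_k$ be the event that $y_k\in D$, that $y_{k+\ell_i}=b^i_{\la_0}(y_k)$, and that the shifted orbit $(y_{k+\ell_i+j})_{j\geq0}$ follows some $h\in\cH$. Apply Lemma~\ref{lm:product} to the sets $b^i_{\la_0}(A)$ with $A\subset D$, and use stationarity and bounded distortion. This gives the following.

\begin{lemma}\label{lm:block}
The probability of $\cB^i_k$ is positive and does not depend on $k$. Conditionally on $\cB^i_k$, the law of $(y_k,h)$ is comparable to $\omega|_D\otimes m$, with constants independent of $k$ and $M$.
\end{lemma}

\section{Moving the backward orbits along a disc}\label{sec:moving}

Let $\varphi$ be a disc in a fixed small neighborhood of $\la_0$. Replacing $\varphi(\zeta)$ by $\varphi(\zeta^{(2d-2)!})$ changes neither the defect nor the distribution of the boundary values. So, by Puiseux's theorem, we always assume that the critical points of $f_{\varphi(\zeta)}$ are holomorphic functions near $\zeta=0$. They can be continued along every path in $\overline\D$ which avoids a certain finite subset of $\overline\D\setminus\{0\}$.

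Let $(\zeta_t)_{0\leq t\leq\tau}$ be a Brownian motion started at $0$, stopped on $\partial\D$, and independent of $(y_k)$. Set $\la_t:=\varphi(\zeta_t)$. We write $g_t,F_t,G_t,a_t$ for $f_{\la_t},F_{\la_t},G_{\la_t},a_{\la_t}$, and $g:=g_\tau$. A holomorphic germ continued along this path is a local martingale. Composing it with a bounded continuous psh function gives a submartingale.

Given $y_0$ and $k$, only finitely many $\zeta\in\overline\D$ make $y_0$ a critical value of $f_{\varphi(\zeta)}^k$, and $\zeta=0$ is not one of them. The path avoids them almost surely. So there are unique continuous paths $y_k(t)$ with
\[g_t^k(y_k(t))=y_0,\qquad y_k(0)=y_k .\]
Note that the base point $y_0$ does not move. The same continuation defines a bijection $y\mapsto y(\tau)$ from $f^{-k}(y_0)$ to $g^{-k}(y_0)$. If $Z$ is a lift of $y_0$ of norm $1$, we lift $y(t)$ continuously to $Y(t)$ with $F_t^k(Y(t))=Z$. Then
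\begin{equation}\label{eq:lift}
G_t(Y(t))=d^{-k}G_t(Z).
\end{equation}
We study the change in the derivative,
\[S_k:=\log|Dg^k(y_k(\tau))|-\log|Df^k(y_k)| .\]
We say that $\varphi$ is \emph{$N$-stable} if $d^N\eps(\varphi)\leq1$. It is then $k$-stable for all $k\leq N$.

\subsection{Conservation of area}

\begin{lemma}\label{lm:tight}
For every $\eta>0$ there is $R>0$ such that $\bP(|S_N|>R)\leq\eta$ for every $N$ and every $N$-stable disc.
\end{lemma}

\begin{proof}
Let $\cG:=\cG_K\cap\{u(y_N)\leq K\}$. By stationarity we can fix $K$, independently of $N$, so that $\bP(\cG)\geq1-\eta/2$. It suffices to bound $\bE[\one_\cG|S_N|]$ in terms of $K$.

\emph{The negative part.} For almost every Brownian path, the conditional expectation of $\one_\cG\, e^{-2S_N}$ is at most
\[K\int\sum_{f^N(y)=z}\frac{d\omega(z)}{|Dg^N(y(\tau))|^2}=K\int\sum_{g^N(y')=z}\frac{d\omega(z)}{|Dg^N(y')|^2}=K ,\]
by the change of variables formula. Hence $\bE[\one_\cG\, S_N^-]\leq K$.

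\emph{The mean.} Fix $1\leq k\leq N$, a base point $z$, and $y\in f^{-k}(z)$. The process $\log|\det DF_t(Y(t))|$ is a local martingale. It is bounded above, so it is a submartingale. By \eqref{eq:a} and \eqref{eq:lift}, it differs from $a_t(y(t))+\log d$ by $O(d^{-k})$. So, for a suitable constant $C$,
\[\delta_k(y):=\bE\big[a_\tau(y(\tau))\big]-a_0(y)+Cd^{-k}\geq0 ,\]
where the expectation is over the Brownian path. Summing over the $d^k$ preimages of $z$ and applying Lemma~\ref{lm:average} to $g$ and to $f$, we find
\[\int\sum_{f^k(y)=z}\delta_k(y)\,d\omega(z)\leq d^k\eps(\varphi)+C\leq C .\]
On $\cG_K$ we have $u(y_0)\pi_k(y_k)\leq K^2e^{-k/K}$. As $\delta_k\geq0$, it follows that
\[\bE[\one_\cG\,\delta_k(y_k)]\leq CK^2e^{-k/K}.\]
By \eqref{eq:cob}, $S_N=\sum_{k=1}^N\big(a_\tau(y_k(\tau))-a_0(y_k)\big)+O(1)$. So the conditional expectation of $S_N$ given the backward orbit is at most $C+\sum_{k\leq N}\delta_k(y_k)$. The event $\cG$ depends only on the backward orbit, and $|S_N|=S_N+2S_N^-$. Therefore
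\[\bE[\one_\cG|S_N|]\leq C+CK^2\sum_{k\geq1}e^{-k/K}+2K.\qedhere\]
\end{proof}

\subsection{Most branches remain univalent}

Let $\Delta_k:=\D\big(z_0,(3+\frac1{k+1})s\big)$, so that $D'\subset\Delta_k\subset D''$. We say that $h\in\cH$ \emph{survives to depth $k$}, for a given Brownian path, if $h_k|_{\Delta_k}$ extends to a continuous family $(h_{k,t})_{0\leq t\leq\tau}$ of holomorphic inverse branches of $g_t^k$ on $\Delta_k$. It then survives to all smaller depths.

\begin{lemma}\label{lm:survive}
For every $\eta>0$ there is a neighborhood of $\la_0$ such that, for every $N$ and every $N$-stable disc in this neighborhood,
\[\bP(y_0\in D,\ h\in\cH,\ h\text{ does not survive to depth }N)\leq\eta .\]
\end{lemma}

\begin{proof}
Let $1\leq k\leq N$. Suppose that $h$ survives to depth $k-1$ but not to depth $k$. Then $h_{k-1,t}(\Delta_k)$ contains a critical value of $g_t$ for some $t$, since otherwise we could lift this family by $g_t$. Let $n_k$ be the number of surviving maps $h_{k-1}$ for which this happens. It depends only on the Brownian path. We claim that
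\begin{equation}\label{eq:nk}
\bE[n_k]\leq Ck^4 .
\end{equation}

Let $c(t)$ be one of the $2d-2$ critical points, continued along the path. Put $v(t):=g_t(c(t))$ and $x(t):=g_t^k(c(t))$. Consider a time interval during which $x(t)\in\Delta_{k-1}$. By uniqueness of lifts, the equality $v(t)=h_{k-1,t}(x(t))$ holds either throughout the interval or nowhere in it. For the same reason, distinct surviving maps $h_{k-1}$ have disjoint images at all times. So $x$ must leave $\Delta_{k-1}$ between two visits of $v$ to distinct sets $h_{k-1,t}(\Delta_k)$. The contribution of $c$ to $n_k$ is thus at most $1+J$, where $J$ is the number of crossings of $x$ from $\overline{\Delta_k}$ to $\partial\Delta_{k-1}$.

The process $\xi_t:=\log\|F_t^k(\sigma(c(t)))\|$ is a bounded submartingale, and $\xi_t=d^kG_t(\sigma(c(t)))+O(1)$. The processes $G_t(\sigma(c(t)))$ are also submartingales. By \eqref{eq:demarco}, their mean increments add up to $\eps(\varphi)$. Hence
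\[\bE[\xi_\tau]-\xi_0\leq d^k\eps(\varphi)+C\leq C .\]

While $x(t)\in\overline{D''}$, the process $\xi_t-\frac12\log(1+|x(t)|^2)$ is a bounded martingale. Choose $\theta>0$ such that $\frac12\log(1+|z|^2)-\theta|z|^2$ is subharmonic near $\overline{D''}$. Let $T_j$ be the successive entrance times of $x$ into $\overline{\Delta_k}$, and $T'_j$ the following exit times from $\Delta_{k-1}$, all truncated at $\tau$. Optional stopping gives
\[\bE[\xi_\tau]-\xi_0\geq\sum_j\bE\big[\xi_{T'_j}-\xi_{T_j}\big]\geq\theta\sum_j\bE\,|x(T'_j)-x(T_j)|^2\geq\frac{\theta s^2}{k^2(k+1)^2}\,\bE[J].\]
This proves \eqref{eq:nk}.

Now choose $K$ with $\bP(\cG_K)\geq1-\eta/2$. Given $y_0$ and the path, a first failure at depth $k$ leaves at most $n_k$ possibilities for $y_{k-1}$. Within $\cG_K$, it therefore has probability at most $Ck^4Ke^{-(k-1)/K}$. Choose $k_0$ so that the sum of these bounds over $k>k_0$ is at most $\eta/2$. There are only finitely many maps $h_k$ with $1\leq k\leq k_0$, and they all persist on $\Delta_k\Subset D''$ for $\la$ close to $\la_0$. So, in a small enough neighborhood, there is no failure at depth $k\leq k_0$.
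\end{proof}

\subsection{A deep preimage stays put with definite probability}

\begin{lemma}\label{lm:stay}
There are $c_0>0$ and a neighborhood of $\la_0$ such that, for every disc in this neighborhood, every $k$ and almost every $y\in D$,
\[\bP\big(y_k(t)\in D'\text{ for all }t\leq\tau\ \big|\ y_k=y\big)\geq c_0 .\]
\end{lemma}

\begin{proof}
Let $\beta$ be the supremum of $\|G_\la-G_{\la_0}\|_\infty$ over the neighborhood. Let $T$ be the exit time of $y(t)$ from $D'$, truncated at $\tau$. For $t\leq T$, write $Y(t)=e(t)\,(y(t),1)$. Then $\log|e(t)|$ is a bounded martingale, and \eqref{eq:lift} reads
\[G_t(y(t),1)+\log|e(t)|=d^{-k}G_t(Z).\]
Comparing expectations at the times $0$ and $T$, we obtain
\[\bE\big[G_0(y(T),1)\big]\leq G_0(y,1)+2\beta .\]
On $\overline{D'}$, write $G_0(\cdot,1)$ as a harmonic function minus a continuous function $\Gamma\geq0$ vanishing on $\partial D'$. Since $\mu_{\la_0}(D')>0$, we have $\Gamma>0$ in $D'$. The harmonic part gives a martingale, so
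\[\bP\big(y(T)\in D'\big)\max\Gamma\ \geq\ \bE[\Gamma(y(T))]\ \geq\ \Gamma(y)-2\beta .\]
For $\beta$ small, we can take $c_0:=\min_{\overline D}\Gamma/(2\max\Gamma)$.
\end{proof}

\subsection{Proof of Theorem~\ref{tm:family}}

Assume that $(dd^cL)^n=0$ near $\la_0$. Fix a small $\eta>0$, and let $R$ be given by Lemma~\ref{lm:tight}. Below, the constants $C$ and $c_1$ do not depend on $\eta$, on $M$, on $N$, or on the disc.

\medskip
\noindent\textbf{Step 1: discs along which a multiplier moves.}
Choose $0<r<r'$ with $4qr^2/r'^2\leq c_0/4$. Let $\Omega$ be the component containing $\la_0$ of
\[\{|\re w_i|<2r\text{ and }|\im w_i|<2r'\text{ for all }i\}.\]
By Lemma~\ref{lm:cycles}, we can take $r'$ so small that $\Omega$ is relatively compact in all the neighborhoods of $\la_0$ introduced so far. The set
\[Q:=\{\la\in\Omega\, ;\ |\re w_i(\la)|\leq r\text{ and }|\im w_i(\la)|\leq r'\text{ for all }i\}\]
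is then compact. For every $N$, Lemma~\ref{lm:discs} gives an $N$-stable disc in $\Omega$ with $\bP(\la_\tau\in Q)\leq c_0/4$.

The mean value property gives $\bE[w_i(\la_\tau)^2]=0$. So $\bE|\im w_i(\la_\tau)|^2=\bE|\re w_i(\la_\tau)|^2\leq4r^2$. By Chebyshev's inequality, the probability that $|\im w_i(\la_\tau)|>r'$ for some $i$ is at most $c_0/4$. Therefore
\begin{equation}\label{eq:moves}
\bP\Big(\max_i|\re w_i(\la_\tau)|>r\Big)\geq1-c_0/2 .
\end{equation}

Consider the events
\[\cT^i_k:=\big\{y_k(t)\in D'\text{ for all }t\leq\tau,\ \text{ and }\ |\re w_i(\la_\tau)|>r\big\}.\]
Like $S_k$, they depend only on $y_k$ and on the Brownian path. By Lemma~\ref{lm:stay} and \eqref{eq:moves}, we have $\sum_i\bP(\cT^i_k\mid y_k=y)\geq c_0/2$ for almost every $y\in D$. By Lemma~\ref{lm:block}, there is then $c_1>0$ such that
\begin{equation}\label{eq:lower}
\sum_{i=1}^q\bP(\cT^i_k\mid\cB^i_k)\geq c_1\qquad\text{for all }k.
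\end{equation}

\medskip
\noindent\textbf{Step 2: the effect of one long visit.}
For a given Brownian path, call $h\in\cH$ \emph{$j$-good} if it survives to depth $j$ and
\[\big|\log|Dh_j(z)|-\log|Dh_{j,\tau}(z')|\big|\leq R+C\qquad\text{for all }z,z'\in D.\]
Here $C$ is given by bounded distortion. It is chosen so that $h$ is $j$-good whenever $y_0\in D$, the orbit follows $h$, the branch $h$ survives to depth $j$, and $|S_j|\leq R$. Lemmas~\ref{lm:tight} and~\ref{lm:survive} thus give
\begin{equation}\label{eq:good}
\bE\big[m(\{h\text{ is not }j\text{-good}\})\big]\leq2\eta\qquad(j\leq N).
\end{equation}

Let $k\leq N-\ell_i$ and $j:=N-k-\ell_i$. Suppose that $\cB^i_k$ and $\cT^i_k$ occur, and that the branch $h$ appearing in $\cB^i_k$ is $j$-good. By uniqueness of lifts, for all $t\leq\tau$,
\[y_{k+\ell_i}(t)=b^i_{\la_t}(y_k(t))\in D\qquad\text{and}\qquad y_N(t)=h_{j,t}(y_{k+\ell_i}(t)).\]
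The chain rule and \eqref{eq:block} then give
\[\big|S_N-S_k-M\re w_i(\la_\tau)\big|\leq R+C .\]
We now fix $M$ with $Mr>3R+C$. Then, on $\cB^i_k\cap\cT^i_k$, at least one of the following holds:
\begin{enumerate}
\item[(a)] $h$ is not $j$-good;
\item[(b)] $|S_k|>R$;
\item[(c)] $|S_N|>R$.
\end{enumerate}

\medskip
\noindent\textbf{Step 3: each alternative is unlikely, even given $\cB^i_k$.}
By \eqref{eq:good} and Lemma~\ref{lm:block}, the conditional probability of (a) is at most $C\eta$.

For (b), let $\vartheta(\eta)$ be the supremum of $\int\chi\,d\omega$ over all measurable $\chi:\P^1\to[0,1]$ with $\int\chi\,d\nu\leq\eta$. Since $\omega$ is absolutely continuous with respect to $\nu$, we have $\vartheta(\eta)\to0$ as $\eta\to0$. By Lemma~\ref{lm:tight}, we may take $\chi(y)=\bP(|S_k|>R\mid y_k=y)$. Lemma~\ref{lm:block} then bounds the conditional probability of (b) by $C\vartheta(\eta)$.

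For (c), we average over $0\leq k<N':=N-\max_i\ell_i$. The backward orbit is an ergodic stationary process, by Lemma~\ref{lm:product}. So $\frac1{N'}\sum_{k<N'}\one_{\cB^i_k}$ converges to $\bP(\cB^i_0)$ in $L^1$ as $N\to\infty$. This convergence does not involve the disc. Since the event (c) does not depend on $k$, Lemma~\ref{lm:tight} gives
\[\frac1{N'}\sum_{k<N'}\bP\big(|S_N|>R\ \big|\ \cB^i_k\big)\leq\bP(|S_N|>R)+o(1)\leq\eta+o(1).\]

We average \eqref{eq:lower} over $k<N'$, apply Step 2, and let $N\to\infty$ with $M$ fixed. This yields
\[c_1\leq C\big(\eta+\vartheta(\eta)\big),\]
which is false for $\eta$ small. The proof of Theorem~\ref{tm:family} is complete.\qed

\section{Proofs of Theorem~\ref{tm:main} and Corollary~\ref{cor:approx}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{tm:main}]
Let $f$ be stochastic. If $f$ is a flexible Latt\`es map, then $[f]\in\supp(\mu_\bif)$ by \cite{BG}. Otherwise, the conjugates of $f$ form a closed submanifold of $\rat_d$ of dimension $3$. Let $\Lambda$ be a local submanifold of dimension $2d-2$ which is transverse to it at $f$. Theorem~\ref{tm:family} gives $f\in\supp\big((dd^cL|_\Lambda)^{2d-2}\big)$. By the restriction property, $f\in\supp(T_\bif^{2d-2})$, that is, $[f]\in\supp(\mu_\bif)$.

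Conversely, the classes of strictly postcritically finite maps are dense in $\supp(\mu_\bif)$ by \cite{BE}. These maps satisfy the topological Collet--Eckmann condition and have Julia set $\P^1$, so they are stochastic (see \cite{PRL}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
The second assertion follows from Theorem~\ref{tm:main} and \cite{BE}.

For the first, let $f$ be regular or stochastic, with $k$ critical points in $\J_f$. The other $2d-2-k$ critical points converge to attracting cycles, and this persists under perturbation. If $k=0$, then $f$ is hyperbolic. If $k\geq1$, then $f\in\supp(T_\bif^k)$ by Theorem~\ref{tm:main} or Theorem~\ref{tm:regular}. So $f$ is a limit of maps with $k$ distinct irrationally neutral cycles \cite{BB,Ga2}. An arbitrarily small perturbation makes these cycles attracting \cite{Shi}. Each of them then attracts one of the $k$ remaining critical points, and the perturbed map is hyperbolic.
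\end{proof}

Finally, the main theorem of \cite{AGMV} gives a set of positive volume of Collet--Eckmann maps in every neighborhood of a point of $\supp(\mu_\bif)$. By Theorem~\ref{tm:main}, this holds in every neighborhood of every stochastic map.

\end{document}
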